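# Total foliations of closed four-manifolds in every homotopy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every coframe on a closed 4-manifold is homotopic to a coframe consisting of four integrable 1-forms. In particular, every closed parallelizable 4-manifold carries four codimension-one foliations in general position. The corresponding results in dimension three are due to Hardorp and to Asaoka, Dufraine and Noda.

## 1. Introduction

All manifolds, maps and foliations are $C^\infty$. A *coframe* on an $n$-manifold is an $n$-tuple $(\omega_1,\dots,\omega_n)$ of pointwise independent 1-forms. It is a *total foliation* if $\omega_i\wedge d\omega_i=0$ for every $i$.

### Previous results

A single hyperplane field on a closed manifold is homotopic to a foliation, by Wood [W] in dimension three and by Thurston [T2] in general. Hardorp [Ha] proved that every closed orientable 3-manifold has a total foliation. Asaoka, Dufraine and Noda [ADN] proved that every coframe on a closed 3-manifold is homotopic to one.

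In higher dimensions, total foliations are known on special closed manifolds, such as products of lower-dimensional examples and $N\times S^1$ with $N$ stably parallelizable (Silberstein [S]). Meigniez [M] constructs foliations complementary to a given one, but with tangencies along Reeb-type components. I know of no previous general existence theorem for total foliations on closed manifolds in any dimension above three.

### The new result

**Theorem.** *Every coframe on a closed 4-manifold is homotopic, through coframes, to a total foliation.*

**Corollary.** *A closed connected oriented 4-manifold has a total foliation if and only if it is spin and its Euler characteristic and signature vanish.*

Indeed, these conditions are equivalent to parallelizability, by the Dold–Whitney classification [DW] and the signature formula. For example, let $X$ be any closed connected spin 4-manifold with signature zero and $\chi(X)=2r\ge0$. Then $X\mathbin{\#}r(S^1\times S^3)$ has a total foliation. Intersecting the foliations in pairs also gives two complementary 2-dimensional foliations on every closed parallelizable 4-manifold.

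I make no claim in dimensions five and higher, where Step 2 of Section 3 fails.

### Tools and plan

We use two published theorems. Let $\widetilde G$ be the group of diffeomorphisms of $\mathbb R$ commuting with $t\mapsto t+1$, and put $\rho_\lambda(t)=t+\lambda$.

**(P)** The group of compactly supported diffeomorphisms of an open interval is perfect [T1, E].

**(H)** There is $\gamma\in\mathbb R$ such that every $\phi\in\widetilde G$ near the identity can be written as $\rho_\lambda\,\psi\rho_\gamma\psi^{-1}\rho_{-\gamma}$, with $(\lambda,\psi)\in\mathbb R\times\widetilde G$ depending smoothly on $\phi$. This is Herman's theorem [He]; see [HRT, §2] for this formulation.

Section 3 makes the coframe integrable away from finitely many sets of the form (boundary of a coordinate rectangle) × (interval). Section 4 places the singularities in families of closed orbits with adjustable holonomy. This creates further singularities, but a finite system suffices to close up all of them simultaneously. Section 5 then removes them.

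The use of holes, filled by commutators or by Herman's theorem and turbulization, comes from Thurston [T2]. Adjusting holonomy to create attracting closed orbits comes from [Ha, ADN]. The splitting in Section 3 is a version of Bing doubling. The hypersurface construction in Section 5.3 is analogous to Giroux's convex surfaces [G].

## 2. Singular structures

Let $M$ be a closed connected 4-manifold with a coframe. Put $\xi_i=\ker\omega_i$, with its coorientation, and call the index $i$ a *colour*. Let
$$L_i=\bigcap_{k\ne i}\xi_k,$$
oriented by $\omega_i$. Replacing $\omega_i$ by another form positive on $L_i$ preserves the homotopy class, by linear interpolation.

A *singular structure* consists of disjoint compact sets $K_1,\dots,K_4$ and cooriented hyperplane fields $\xi_i$ on $M\setminus K_i$. They must be in general position on $M^\circ=M\setminus\bigcup K_i$. Near $K_i$, the other three fields must remain in general position, and $\xi_i$ must be positively transverse to an orientation of $L_i$. Replacing $\omega_i$ near $K_i$ by a smooth form positive on $L_i$ gives a well-defined homotopy class of coframes.

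An *$i$-move* changes $\xi_i$ and $K_i$, away from the other $K_k$, keeping $\xi_i$ positively transverse to $L_i$. **Every $i$-move preserves the homotopy class.**

A *chart* is an open subset of $M^\circ$ embedded in $\mathbb R^4$ so that $\xi_k=\ker dx_k$, with coorientations, for all $k$. A *box* is a product of compact intervals, some of which may be points.

### Flat bundles

Let $F$ be a compact interval or the circle. Correspondingly, let $G$ be the group of diffeomorphisms equal to the identity near the endpoints, or $\widetilde G$. Consider a foliation of $N\times F$ transverse to the fibres and, in the interval case, horizontal near the endpoints. This is a flat $G$-bundle with a smooth trivialization.

Since $G$ is convex, a smooth trivialization given near a closed subset of $N$ extends over $N$ by a partition of unity. Hence:

**(F)** Over a region of $N$, the foliation can be replaced by any flat $G$-bundle isomorphic to it near the frontier of the region. The new bundle may be defined only off a link. If the data vary continuously with a parameter, the result can be chosen to do so.

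When the fibres are $L_i$-orbits, this replacement is an $i$-move.

### Holes

A *hole of colour $i$* is an embedded $N\times I$. Here $N\subset\mathbb R^3$ is a solid torus neighbourhood of a knot $Z$, with coordinates $x_k$ for $k\ne i$, and $I$ is an interval with coordinate $z$. We require:

- $\xi_k=\ker dx_k$ near $N\times I$ for $k\neq i$;
- the singular set in $N\times I$ is the *core* $Z\times J$, for a compact interval $J\subset\operatorname{int}I$;
- $\xi_i=\ker dz$ for $z\notin J$;
- on $(N\setminus Z)\times J$, the field $\xi_i$ is a flat bundle with trivial holonomy along some longitude.

### Screens and rings

A *screen of colour $i$* is a box $R\times\{c\}\times J$ in a chart. Here $J$ is an interval of the coordinate $z=x_i$, $c$ is a value of another coordinate $x_j$, and $R$ is a rectangle in the remaining two coordinates. Its *rim* is $\partial R\times\{c\}\times J$.

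Let $\phi$ be a diffeomorphism supported in $\operatorname{int}J$. To *shear by $\phi$* is to cut along the screen and reglue, so that an $L_j$-orbit arriving at height $z$ leaves at height $\phi(z)$. The rim becomes singular.

This is an $i$-move supported arbitrarily near the screen. To see this, choose a smooth function $\tau:\mathbb R^3\setminus(R\times\{c\})\to[0,1]$ that is supported in a thin layer $R\times[c,c+\eta]$ and equals $1$ just above $\operatorname{int}R$. Define the new $\xi_i$ off the screen by the function
$$z'=(1-\tau)z+\tau\phi(z).$$
Its level sets extend smoothly across the screen, except at the rim. Using $z'$ as coordinate identifies the result with the reglued structure. Through this identification we regard the structure off the screen as unchanged.

A *ring* is a hole with $Z=\partial R\times\{c\}$ on which the structure is the restriction of this shear model. Only a neighbourhood of the rim is present in $M$; the middle of the screen need not exist. We call the interior of the hole its *ring chart*.

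In a ring chart, $L_i$-orbits are vertical, and all other orbits project to coordinate lines in $\mathbb R^3$.

## 3. Reduction to rings

**Proposition 1.** *Every homotopy class of coframes contains a singular structure with these properties:*

1. *all four fields are integrable, and the singular set consists of the cores of finitely many disjoint rings;*
2. *for each $j$, any point of $M^\circ$ can be joined to any other by a path in $M^\circ$ positively transverse to $\xi_j$.*

### Step 1: integrability outside holes

Treat $i=1,\dots,4$ in turn. Suppose that $\xi_k$ is integrable for $k<i$, and that the singular set lies in finitely many disjoint holes of these colours.

Choose a function $f$ on $M$ equal to $x_i$ near each existing hole. The set where $df$ is not positive on $L_i$ is compact and misses the holes. Each of its points is the centre of a flow box $D\times[-2,2]$ of $L_i$, disjoint from the holes, with coordinates $x_k$, $k\ne i$, on the 3-ball $D$. We choose these so that:

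- $x_k$ defines $\xi_k$ for $k<i$;
- for $k>i$, $dx_k$ is so close to $\omega_k$ that interpolation keeps the three forms of colours other than $i$ independent.

Cover the compact set by finitely many smaller boxes $D'\times[-1,1]$.

For each box in turn, choose finitely many functions $w_\beta\ge0$, supported inside small balls $D_\beta\subset D$, with positive sum on $D'$. Choose distinct levels $s_\beta\in(1,2)$ so that the discs $D_\beta\times\{s_\beta\}$ miss all discs chosen earlier. This is possible for small balls because the earlier discs are transverse to $L_i$.

Let $\kappa_\beta(s)$ vanish near $-2$, be nondecreasing below $s_\beta$, and have positive derivative on $[-1,1]$. Let it equal $1$ just below $s_\beta$ and $0$ above $s_\beta$. Add a large multiple of $\sum w_\beta\kappa_\beta$ to $f$. The new $f$ has positive derivative along $L_i$, but jumps across finitely many disjoint discs.

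Near one such disc there is a fibre coordinate $t\in[-4\eta,4\eta]$ in which
$$f=t+u(x)\quad(t<0),\qquad f=t+u(x)-v(x)\quad(t>0),$$
where $v$ vanishes near the boundary of the disc. We join these two foliations using a model over the $(u,v)$-plane.

On $\mathbb R^2\times\mathbb R$, consider the connection
$$\alpha=dt+du-\chi(t)\,dv,$$
where $\chi=0$ for $t\le-\eta$ and $\chi=1$ for $t\ge\eta$. Take a fine square grid containing the line $v=0$. Let $\Lambda$ consist of one interior point of each square, chosen to be a regular value of $x\mapsto(u(x),v(x))$. Smoothing radial projection gives a smooth map $r$ from $\mathbb R^2\setminus\Lambda$ to the 1-skeleton, preserving each closed cell.

Let $P_p$ be $\alpha$-parallel transport along the segment from $p$ to $r(p)$. Pull back $\ker\alpha$ by
$$(p,t)\longmapsto(r(p),P_p(t)).$$
The resulting connection is flat, since $r$ has rank at most one. It agrees with $\ker\alpha$ on restriction to the line $v=0$. For a fine grid it also agrees with $\ker\alpha$ where $|t|\ge2\eta$, because the map then preserves the first integral $t+u$ or $t+u-v$.

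Pull this connection back by $(u(x),v(x),t)$. It joins smoothly to $\ker df$ and defines the new $\xi_i$. It is singular only over the link $(u,v)^{-1}(\Lambda)$. Near each component it is pulled back from a punctured disc. After a smooth change of fibre coordinate making it horizontal near both ends, this is a hole.

Finally, interpolate $\omega_k$ to $dx_k$ near the new holes for $k>i$. This preserves $L_i$ and the homotopy class, and completes the induction.

### Step 2: replacing holes by rings

All changes in this step use (F). By (P), the meridional holonomy of a hole is a product of commutators. Replacing its knot by parallel copies, we may assume that the holonomy is
$$\psi_1\psi_2\psi_1^{-1}\psi_2^{-1}.$$

Write $N=S^1\times D^2$, with trivial holonomy along $S^1$. Take two arcs $\ell_1,\ell_2\subset D^2$ crossing once. The four loops that run from the crossing along an arm and around its endpoint freely generate the fundamental group of the four-punctured disc. Their product in cyclic order is the boundary loop. Assign them the holonomies $\psi_1,\psi_2,\psi_1^{-1},\psi_2^{-1}$.

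This replaces the hole by a flat bundle off $\partial A_1\cup\partial A_2$, where $A_s=S^1\times\ell_s$. Choose a thin neighbourhood $O_s$ of $A_s$ missing the boundary of the other annulus. Over $O_s\setminus\partial A_s$, the bundle is obtained from the trivial bundle by cutting along $A_s$ and regluing by $\psi_s$.

By a small isotopy, put $\partial A_1$ in the 1-skeleton of a fine rational cubical grid in $\mathbb R^3$. Put $\partial A_2$ in the 1-skeleton of its translate by $(\sqrt2,\sqrt2,\sqrt2)$. **These two 1-skeleta are disjoint.**

The bundle over $O_s\setminus\partial A_s$ depends only on intersection numbers with $A_s$. After refining the grids, we may therefore describe it by cutting along a homologous cellular chain
$$C_s=\sum_R m_R R\subset O_s,\qquad \partial C_s=\partial A_s,$$
and regluing each square $R$ by $\psi_s^{m_R}$.

Shrink each square slightly to a concentric square $R'$, and put $C_s'=\sum m_RR'$. The bundles cut along $C_s$ and $C_s'$ agree outside a thin neighbourhood of the edges of these squares. The neighbourhoods for $s=1$ and $s=2$ are disjoint, so both replacements can be made.

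The singular link now consists of the disjoint curves $\partial R'$. Near each of them the bundle is that of a shear along $R'$. Using the model trivialization there gives rings.

### Step 3: transverse paths

The ring model shows that a fixed compact subset of $M^\circ$ meets every leaf of every $\xi_j$. For each $j$, we can thus choose finitely many short $L_j$-segments whose interiors meet all leaves of $\xi_j$. Take all these segments to be disjoint.

Enclose each segment in a thin screen of colour $j$, lying in its own box. Shear by a diffeomorphism that moves every level of the segment upwards. This adds finitely many rings.

Fix $j$. Call two points equivalent if each can be reached from the other by leafwise and positively transverse arcs for $\xi_j$. Near a screen of colour $j$, travelling around the rim within a leaf raises or lowers the level. Hence all nearby points at the levels of its segment are equivalent.

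Any path in an old leaf, with endpoints off the screens, can be diverted around the screens. Consequently the equivalence classes are open in the connected complement of the screens in $M^\circ$, and there is only one class.

Adding short transverse arcs at the endpoints and tilting the leafwise pieces gives the paths required in Proposition 1. ∎

## 4. Closing up the singularities

Fix a structure as in Proposition 1. From now on, "ring" means one of its rings.

### 4.1 Plates and funnels

A *plate of direction $j$ and rank $m\le2$* is a box $P=V\times[c_-,c_+]$, where $\dim V=m$ and the last factor is an $x_j$-interval. Its *ends* are $P_\pm=V\times\{c_\pm\}$.

We will close up the $L_j$-orbits near a plate by contracting them into a thin tube, one coordinate at a time. The following sets mark where the contractions will occur.

For an $m$-dimensional box $V\subset\{x_j=c\}$, define the *funnel* $\Phi(V,\pm j)$ by induction.

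If $m=0$, it is the point $V$. We call this point a *terminal* and associate to it the ray in direction $\pm e_j$.

If $m>0$, choose a coordinate direction $k$ of $V$. Let $Q$ be a slightly larger $m$-box containing $V$ in its relative interior. Regard $Q$ as a plate of direction $k$ and rank $m-1$. Let $V'$ be the middle section of $V$ orthogonal to $e_k$. For small $\eta>0$, put
$$
\begin{aligned}
\Phi(V,\pm j)={}&Q\ \cup\ \Phi(Q_+,+k)\ \cup\ \Phi(Q_-,-k)\\
&\cup\ (V'\pm[0,\eta]e_j)\ \cup\ \Phi(V'\pm\eta e_j,\pm j).
\end{aligned}
$$
The box $V'\pm[0,\eta]e_j$ is called a *neck*.

A funnel is a finite union of boxes of dimension at most two, and fits in any neighbourhood of $V$. The three smaller funnels in the formula, together with their rays, lie in the disjoint sets
$$\{x_j=c,\ x_k\ge\max\nolimits_Q x_k\},\quad
\{x_j=c,\ x_k\le\min\nolimits_Q x_k\},\quad
\{\pm(x_j-c)\ge\eta\}.$$
Induction gives:

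**(R)** The rays of a funnel are pairwise disjoint and meet the funnel only at their terminals.

Give each plate $P$ the two funnels $\Phi(P_\pm,\pm j)$. Following the successive necks from $P_+$ or $P_-$ leads to the *outgoing* or *incoming terminal of $P$*. The plates $Q$ encountered along the way are its *children*. They have smaller rank, and their own funnels are already included in the construction.

For each ring, normalize $R=[0,1]^2$ and choose $J'$ with $J\subset\operatorname{int}J'$ and $J'\subset\operatorname{int}I$. Regard $R\times\{c\}\times J'$ as a plate whose direction is one of the directions of $R$. Its ends lie in the ring chart, so its funnels can be drawn there.

The union of these funnels with $\partial R\times\{c\}\times J'$ is the *obstacle* of the ring. It is compact and two-dimensional. Its rays miss the core and are orbits for as long as they remain in the ring chart.

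### 4.2 Valves

Fix a metric on $M$. Choose $\delta>0$ so that the $10\delta$-neighbourhood of each obstacle lies in its ring chart. Require also that every set of diameter less than $10\delta$ lie in a chart or a ring chart.

A *$j$-valve* is a three-dimensional box in a leaf of $\xi_j$, contained in a chart.

**Lemma 2.** *There is a finite family of disjoint valves, each of diameter less than $\delta$ and disjoint from the obstacles, with the following properties for every $j$. The properties persist when the valves are moved slightly.*

1. *Every forward or backward $L_j$-orbit in $M^\circ$ has an initial arc that ends in the interior of a $j$-valve or runs into a core. This arc has diameter less than $3\delta$, or stays within $2\delta$ of one obstacle.*
2. *Any $j$-valve can be reached from any other by a chain of forward $L_j$-arcs, each joining the interior of one $j$-valve to that of the next.*

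In (2), an arc need not start at the point where the previous one ended.

*Proof.* Treat $j=1,\dots,4$ in turn. A new $j$-valve can always be made disjoint from the other $j$-valves by sliding it slightly along $L_j$, since they meet only countably many plaques of its chart.

Let $U$ be a union of small disjoint open neighbourhoods of the obstacles and of the valves of earlier colours. By the local models, a half-orbit either leaves $U$ or runs into a core.

Cover the compact set $M\setminus U$ by the interiors of finitely many boxes $B$. Choose each inside the interior of a box $B'$ of diameter less than $\delta$ that misses the obstacles and earlier valves. Take as valves two cross-sections of $B'$, one strictly before $B$ and one strictly after it. This proves (1).

For each ordered pair of these $j$-valves, Proposition 1 gives a path between their centres that is positively transverse to $\xi_j$. General position makes it miss the two-dimensional obstacles. It can also be diverted around each earlier valve, since that valve meets a local plaque of $\xi_j$ in a nonseparating rectangle.

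Subdivide the path finely. Consecutive subdivision points lie in a small box, with increasing $x_j$. Insert a valve at an intermediate level, wide enough to meet the $L_j$-orbits through both points in its interior. These valves give the required chain. Every added valve lies on such a chain, so (2) holds for the whole family.

Both constructions tolerate small displacements of the valves. ∎

### 4.3 Connecting the terminals

Replace each $j$-valve by nine close parallel copies, called *stations*. Regard them as plates of rank two, whose directions run three times through the three colours other than $j$. Attach their funnels.

Do this on so small a scale that each valve, with its stations and funnels, lies in a box of diameter less than $\delta$. These boxes are to be disjoint from one another and from the obstacles.

We now have finitely many plates: the ring plates, the stations and all their descendants. No more will be added. Let $E$ be the union of the obstacles, the funnels and the boundaries of the stations. It has dimension at most two.

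From each terminal, follow the orbit in the direction of its ray until it has first passed through the nine stations of a valve. Call this its *initial arc*.

**Lemma 3.** *After a small generic translation of each valve, together with its stations and funnels, all initial arcs exist. They are pairwise disjoint and meet $E$ only at their terminals.*

*Proof.* The arcs starting from an obstacle stay in its ring chart, by Lemma 2. They are therefore pieces of its rays. By (R), they miss its core and meet neither that obstacle again nor one another. Different obstacles have disjoint ring charts.

The points whose orbits run into a core form a set of measure zero. Thus, for almost every translation, the initial arcs from the terminals of a valve exist.

By Lemma 2 and the choice of $\delta$, the box of that valve and all its initial arcs lie in one chart or ring chart. Inside the box, (R) applies; the nine stations and their rays lie in distinct parallel hyperplanes. In either kind of chart, orbits leaving a box do not return to it, and orbits leaving through different faces do not meet outside it. For a ring chart this follows by projection to $\mathbb R^3$. Orbits leaving through distinct points of the same face also remain disjoint. This proves the assertion for arcs and parts of $E$ belonging to the same valve.

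Every remaining incidence involves two different valves, or a valve and an obstacle. The union of the orbits through a set of dimension at most two has measure zero. Also, almost every translate of a two-dimensional box misses a given orbit. Fubini's theorem therefore excludes all these incidences for almost every choice of translations. ∎

For each plate of direction $j$, Lemma 2 gives a chain from the valve reached by its outgoing initial arc to the valve reached by its incoming one. We may assume that each arc of the chain meets just two distinct $j$-valves, at its ends. Prolong it through the stations of both.

These arcs vary in open three-dimensional families. We can therefore choose them successively to miss $E$, the initial arcs and one another.

At each $j$-valve we now have distinct arrival points, paired with distinct departure points. Join each pair by a broken path that follows $L_j$ between stations and jumps within each station parallel to that station's direction. Use the nine stations as follows.

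- The first three make small jumps that put the arrival points in general position.
- The last three do the same, in reverse, for the departure points.
- The middle three change the three coordinates successively to their required values.

In the middle stations, no two paths use the same coordinate line. In the other stations, the jumps are small enough to preserve the order of the crossing points on each line. Smallness and general position also keep the paths disjoint from arcs of other directions. Those arcs miss the stations themselves, because they are tangent to $\xi_j$ and avoid the station boundaries.

For every line carrying a jump, including a jump of length zero, choose a screen in the interior of the station. Its colour is the direction of the station, its rectangle $R$ is a tiny square centred on the line, and its interval $J$ contains all jumps on that line. These *steering screens* are disjoint. Shear each by a diffeomorphism realizing its jumps.

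The outgoing and incoming terminals of every plate are now joined by an actual orbit segment, its *tether*. The tethers are pairwise disjoint.

The holonomy along a tether is a product of three increasing one-dimensional germs. The tether crosses a steering screen of each of these three colours, and the germ of the gluing map at each crossing can be prescribed freely. Choose these germs so that every tether has **identity holonomy in the transverse coordinates of its plate**.

Finally, shorten the rectangle of each ring slightly at both ends in the direction of its plate. Keep the plate and its funnels fixed. By (F), this is a move in a thin neighbourhood of the old core, so it affects no tether. All funnels now lie in the regular set.

### 4.4 Thickening the tethers

The *spine* of a plate is the union of its two ends, the necks leading to its two terminals, and its tether. Distinct plates have disjoint spines. Fix disjoint small neighbourhoods of them.

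For each plate $P=V\times[c_-,c_+]$ of direction $j$, we construct a *return tube* in this neighbourhood. It is an embedded four-dimensional box $\widehat V\times[0,1]$, where $\widehat V$ is a box neighbourhood of $V$ in $\mathbb R^3$. It follows $L_j$ from just before $P_+$ to just after $P_-$, with identity holonomy. We argue by increasing rank.

For rank zero, take a thin tube around the tether.

Once the tube of a child $Q$ has been constructed, thicken $Q$ to a screen in the leaf transverse to its parent's direction. The colour of the screen is the direction of $Q$. Choose its base $R\times\{c\}$ inside the interior of the cross-section of $Q$'s tube. Let its interval $J$ stop short of that tube. We can do this so that the parent's spine crosses the interior of the screen. Any later shear on this screen leaves $Q$'s tube unchanged.

Now let $P$ have positive rank, so that its children already have screens. Its outgoing funnel meets one screen for each coordinate direction of $V$. Shear these screens to contract the corresponding sides of $\widehat V$ towards their midpoints. Use the inverse maps on the incoming funnel.

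Take $\widehat V$ thin enough and the contractions strong enough. The orbits then pass through all the successive screens and enter a thin tube around the tether. Since the tether has identity holonomy, the incoming shears undo the outgoing ones. This constructs the return tube.

Choose the tubes so thin that they pass through the interiors of the steering screens. Tubes crossing the same steering screen should occupy disjoint intervals of its coordinate $z$.

We have obtained the following regions.

**(A)** Let $R\times\{c\}\times J$ be a screen of colour $i$ introduced in this section. The $L_i$-orbits near its rim run along its plate and return through that plate's tube. They fill an embedded $N\times S^1$, where $N\subset\widehat V$ is a thin solid torus around $Z=\partial R\times\{c\}$. There $\xi_k=\ker dx_k$ for $k\ne i$. The field $\xi_i$ is a flat circle bundle over $N\setminus Z$, with trivial holonomy along the planar longitude.

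**(B)** For each ring, take the two sides of its rectangle parallel to the direction of its plate, and continue them through its tube. They give two embedded regions $B\times S^1$, where $B=B_0\times J'\subset\widehat V$ and $B_0$ is a small square.

For sufficiently thin $N$ and $B_0$, these regions are pairwise disjoint, and each meets only the tube of its own plate. Indeed, the spines are disjoint, and two plates meet only where a child contains an end of its parent. Wherever a tube crosses another plate, it passes through the interior of a screen, away from the rim.

## 5. Removing the singularities

### 5.1 Adding holonomy

For each tube, of direction $j$ say, choose a vector field
$$X=\sum_{k\ne j}a_k(x_k)\,\partial_k,$$
where $a_k$ is supported inside the corresponding side of $\widehat V$. We specify $X$ below.

For each $k\ne j$, select a steering screen of colour $k$ crossed by the tube. Just in front of it, replace $dx_k$ by
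$$dx_k+\varepsilon a_k(x_k)\,\mu.$$
Here $\mu$ is the closed form $d\tau$ of the shear model, placed in a thin layer in front of the screen. Inside the tube we take it to depend only on the coordinate along the tube.

This is a $k$-move that preserves integrability and adds no singular set. It composes the gluing map with a flow of $a_k\partial_k$, and it depends smoothly on $\varepsilon$. It affects no other tube, by the choice of supports. Make these changes for all tubes simultaneously.

On a region (A) or (B), with circle coordinate $\theta\in\mathbb R/\mathbb Z$, the added terms have the form $\varepsilon a_k\beta_k(\theta)\,d\theta$, where $\int\beta_k=1$. Let $b_k$ be a periodic primitive of $\beta_k-1$. Replace $x_k$ by its image under the time-$\varepsilon b_k(\theta)$ flow of $a_k\partial_k$. This coordinate change tends to the identity as $\varepsilon\to0$. It turns the kernel of $dx_k+\varepsilon a_k\beta_k\,d\theta$ into that of
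$$dx_k+\varepsilon a_k(x_k)\,d\theta. \tag{1}$$

We choose $X$ using the following observation.

**(X)** Suppose finitely many compact polyhedral domains in $\operatorname{int}\widehat V$ have faces parallel to coordinate planes, with distinct faces in distinct planes. Then $X$ can be chosen to point outwards along every face.

Indeed, this only prescribes the sign of each $a_k$ at finitely many points. The boundaries are Lipschitz graphs in flow boxes of $X$, so their corners can be rounded while keeping transversality.

The domains used below depend only on the structure at $\varepsilon=0$. We thus choose all the fields $X$ first, and then one sufficiently small $\varepsilon>0$.

### 5.2 Filling the regions (A)

Consider a region $N\times S^1$ of colour $i$. Its meridional holonomy $\phi_\varepsilon\in\widetilde G$ depends smoothly on $\varepsilon$.

Write $\phi_0$ as a product of elements close to the identity. Apply (H) to these elements and to $\phi_0^{-1}\phi_\varepsilon$. For small $\varepsilon$, this gives
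$$\phi_\varepsilon=f_{1,\varepsilon}\cdots f_{r,\varepsilon},$$
where each factor is conjugate to a translation and depends continuously on $\varepsilon$. The number $r$ is determined before any $X$ is chosen.

Take $r$ parallel rectangles $Z_m=\partial R\times\{c_m\}$ in $N$, with disjoint polyhedral solid torus neighbourhoods $W_m$. Choose their faces in distinct coordinate planes, including across all screens served by the same tube. Apply (X) and round the corners.

By (F), there is a foliation $\zeta_\varepsilon$ of $(N\setminus\bigcup Z_m)\times S^1$, transverse to the circles and equal to $\xi_i$ near $\partial N\times S^1$. It has holonomy $f_{m,\varepsilon}$ around $Z_m$ and trivial longitudinal holonomy. It depends continuously on $\varepsilon$.

For small $\varepsilon$, compactness shows that $\zeta_\varepsilon$ is positively transverse to the perturbed $L_i$ outside fixed small neighbourhoods of the $Z_m\times S^1$, lying inside the $W_m\times S^1$.

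In the coordinates (1),
$$L_i=\mathbb R(\partial_\theta-\varepsilon X).$$
Thus $L_i$ crosses $\partial W_m\times S^1$ inwards. For small $\varepsilon$, this hypersurface still encloses the singular set over $Z_m$.

Near the hypersurface, the holonomy of $\zeta_\varepsilon$ is generated by one conjugate of a translation. Hence $\zeta_\varepsilon$ is defined there by a closed 1-form $\beta$ positive on $L_i$. The form $d\theta$ is also closed and positive on $L_i$.

Let $s$ be a defining function for the hypersurface, increasing along $L_i$. On a short interval about zero, choose a partition of unity $\chi_-,\chi_0,\chi_+$. Require $\chi_-$ to be supported in $s<0$, $\chi_+$ in $s>0$, and $\chi_0$ away from the endpoints. Put
$$\omega=\chi_-(s)\,\beta+\chi_0(s)\,ds+\chi_+(s)\,d\theta.$$
This form is positive on $L_i$. Locally it involves only $s$ and one closed form, so $\omega\wedge d\omega=0$.

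Use $\zeta_\varepsilon$ outside these collars, $\ker\omega$ on them, and $\ker d\theta$ inside. This is an $i$-move, and it makes the structure a nonsingular total foliation on $N\times S^1$.

### 5.3 Filling the rings

Consider a ring of colour $i$ with gluing map $\phi$. For its tube we will choose $a_i=0$ on $J$. We also choose each $a_k$ to vanish near the endpoints of the corresponding sides of the two boxes $B$, so that the coordinate change in Section 5.1 preserves the regions (B).

Extend the cut of the ring through its return tube, along the strip joining the two ends of its rectangle, and reglue by $\phi$. By (F), this is an $i$-move. It cancels those two ends. The remaining singular set lies in the two regions $B\times S^1$.

Fix one of them, and renumber the colours so that $i=3$ and the tube has direction $4$. The structure on $B\times S^1$ is given by
$$dx_k+\varepsilon a_k(x_k)\,d\theta\quad(k=1,2,3),\qquad d\theta, \tag{2}$$
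with one exception. Over $x_3\in J$, the field $\xi_3$ is a singular flat $J$-bundle. Its boundary holonomy is $\phi^{\pm1}$ around $\partial B_0$ and trivial along $S^1$.

By (P), write $\phi^{\pm1}$ as a product of $g$ commutators supported in $\operatorname{int}J$. We will change the structure so that the base disc $B_0$ is replaced by a surface of genus $g$.

Choose polyhedral balls
$$W_1\subset\operatorname{int}W_2,\qquad W_2\subset\operatorname{int}B,$$
regarding $x_3$ as vertical. The ball $W_2$ is a box with $g$ rectangular wells dug from its top. The wells reach below the levels $J$, but not to the bottom. The ball $W_1$ is a thin vertical box avoiding the wells. Both balls extend above and below $J$, and neither has a horizontal face at a level in $J$.

Choose these balls for both regions of the ring, with all faces in distinct planes. Apply (X), subject to the support conditions above. Round the corners, keeping the boundaries vertical over $J$.

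In $B\times\mathbb R$, with last coordinate $h$, let $H$ be the frontier of
$$\{h\le0\}\ \cup\ (W_1\times[0,1])\ \cup\ (W_2\times[1,2]).$$
Choose $b(h)$ with $b(0)=b(2)=1$ and $b(1)=-1$. The vector field
$$Y=\varepsilon X+b(h)\,\partial_h$$
points outwards along every face of $H$. Round the corners, independently of $x_3$ over $J$, keeping $Y$ transverse.

On $H\times S^1$, consider the four forms
$$dx_k+\varepsilon a_k(x_k)\,d\theta\quad(k=1,2,3),\qquad dh+b(h)\,d\theta. \tag{3}$$
Each is pulled back from a surface, so it is integrable. They are independent because $Y$ is transverse to $H$. Near the boundary, $H$ coincides with $B\times\{0\}$, and (3) agrees with (2).

**The manifold and the homotopy class are unchanged.** The region between the two balls is $S^2\times[0,1]$. Over a collar of this region, $H$ is the product of $S^2$ with a Z-shaped curve, and elsewhere it is horizontal. Straightening this curve gives an isotopy of embeddings
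$$F_t:B\longrightarrow B\times\mathbb R$$
from $H$ to $B\times\{0\}$, fixed near $\partial B$.

Choose positively transverse vector fields $Y_t$ along $F_t$, fixed near $\partial B$, starting at $Y$ and ending at $\varepsilon X+\partial_h$. This is possible because positive transversality is a convex condition. The components of
$$dF_t+Y_t\,d\theta$$
give a homotopy of coframes from (3) to (2), relative to the boundary.

We can now fill the region. First make a 3-move so that $\xi_3$ is given by (2) except in a thin collar of $\partial B_0\times J\times S^1$, where we temporarily allow it to be nonintegrable. Inside, replace (2) by (3).

Over the levels $J$, we have $H=\Sigma\times J$. A horizontal section of $W_1$ is a disc, and a horizontal section of $W_2$ is a disc with $g$ holes. Hence $\Sigma$ is connected, has genus $g$, and has the single boundary component $\partial B_0$. The $J$-fibres are $L_3$-orbits.

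The boundary holonomy of $\xi_3$ extends over $\Sigma\times S^1$: send the standard generators of $\pi_1\Sigma$ to the entries of the $g$ commutators, and send the circle factor to the identity. By (F), a final 3-move makes $\xi_3$ integrable throughout the region, with its original boundary values.

### 5.4 Conclusion

The regions (A) and (B) are pairwise disjoint. Once the ring cuts have been extended, they contain the whole singular set, and the structure is a total foliation outside them. Sections 5.2 and 5.3 extend it over each region, relative to the boundary and in the same homotopy class.

The result is a smooth total foliation of $M$ homotopic to the given coframe. ∎

## References

[ADN] M. Asaoka, E. Dufraine and T. Noda, *Homotopy classes of total foliations*, Comment. Math. Helv. 87 (2012), 271–302; arXiv:0706.1879.

[DW] A. Dold and H. Whitney, *Classification of oriented sphere bundles over a 4-complex*, Ann. of Math. 69 (1959), 667–677.

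[E] D. B. A. Epstein, *Commutators of $C^\infty$-diffeomorphisms*, Comment. Math. Helv. 59 (1984), 111–122.

[G] E. Giroux, *Convexité en topologie de contact*, Comment. Math. Helv. 66 (1991), 637–677.

[Ha] D. Hardorp, *All compact orientable three dimensional manifolds admit total foliations*, Mem. Amer. Math. Soc. 26 (1980), no. 233.

[He] M. R. Herman, *Sur le groupe des difféomorphismes du tore*, Ann. Inst. Fourier 23 (1973), no. 2, 75–86.

[HRT] S. Haller, T. Rybicki and J. Teichmann, *Smooth perfectness for the group of diffeomorphisms*, arXiv:math/0409605.

[M] G. Meigniez, *Quasi-complementary foliations and the Mather–Thurston theorem*, arXiv:1808.02377.

[S] E. Silberstein, *Multifoliations on $M^n\times S^1$ where $M^n$ is a stably parallelizable manifold*, Proc. London Math. Soc. (3) 35 (1977).

[T1] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974), 304–307.

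[T2] W. Thurston, *Existence of codimension-one foliations*, Ann. of Math. 104 (1976), 249–268.

[W] J. W. Wood, *Foliations on 3-manifolds*, Ann. of Math. 89 (1969), 336–358.
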